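\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sk}{\mathscr{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\br}[1]{\langle#1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Unitary representations of skein algebras of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the parameters $q$ on the unit circle for which the Kauffman bracket skein algebra of a closed surface of genus $g\ge2$ has a $*$-representation by bounded operators. One exists exactly when $q^4=e^{\pm2\pi i/N}$ for an integer $N$, or when $q^{4(g-1)}=1$. If $N\ge4$ does not divide $g-1$, the only irreducible ones are the Witten--Reshetikhin--Turaev representation and its sign twists. If $q^{4(g-1)}=1$, there are uncountably many. The proof uses the signs and zeros of the weights by which curves shift the eigenvalues of other curves.
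\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be an oriented surface and $q\in\C^\times$. The Kauffman bracket skein algebra $\Sk_q(\Sigma)$ of Przytycki \cite{Pr} and Turaev \cite{Tu} is spanned by framed links in $\Sigma\times(-1,1)$, subject to
\[
L_\times=qL_0+q^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-q^2-q^{-2})L.
\]
It deforms the coordinate ring of the $SL_2$-character variety \cite{Bul,PS}, and it models the Wilson loop observables of Chern--Simons theory.

When $|q|=1$, reversing the interval defines an antilinear anti-involution $*$ that fixes every simple closed curve. A \emph{unitary representation} is a unital $*$-homomorphism from $\Sk_q(\Sigma)$ to the bounded operators on a nonzero Hilbert space. These are the candidate quantizations of the $SU(2)$-character variety, and we want to classify them. Two sources of examples are standard.

\begin{thm}[\cite{FG}]
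The skein algebra of the closed torus embeds in a noncommutative torus. In particular, it has unitary representations whenever $|q|=1$.
\end{thm}

\begin{thm}[\cite{BHMV}]
If $q^4=e^{\pm2\pi i/N}$ with $N\ge2$, the Witten--Reshetikhin--Turaev (WRT) representation of the skein algebra of a closed surface is unitary.
\end{thm}

The parameters in the second theorem are those that positivity selects for the Temperley--Lieb algebras \cite{Jo,We}. That argument concerns tangles with endpoints, on which a representation of $\Sk_q(\Sigma)$ imposes no positivity. It therefore says nothing about whether the level must be quantized for a closed surface, or whether the WRT Hilbert space is the only one. Our goal is to answer these two questions.

\begin{thm}[Theorem~\ref{thm-main} and Propositions~\ref{prop-wrt} and \ref{prop-ab}]\label{thm-intro}
Let $\Sigma$ be closed of genus $g\ge2$, and let $|q|=1$.
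\begin{enumerate}
\item $\Sk_q(\Sigma)$ has a unitary representation if and only if $q^4=e^{\pm2\pi i/N}$ for some integer $N\ge2$, or $q^{4(g-1)}=1$. In particular, it has none unless $q$ is a root of unity.
\item Suppose $q^4=e^{\pm2\pi i/N}$, where $N\ge4$ does not divide $g-1$. Then every irreducible unitary representation is the WRT representation twisted by a class in $H^1(\Sigma;\Z/2)$. Hence the enveloping $C^*$-algebra is finite dimensional.
\item If $q^{4(g-1)}=1$, there are uncountably many inequivalent irreducible unitary representations.
\end{enumerate}
\end{thm}

Part (1) covers every $q$ on the unit circle. For each genus there remain finitely many $q$, those with $q^4$ of order $2$, $3$ or a divisor of $g-1$, at which we construct unitary representations but do not classify them.

The method comes from Yu's computation of the Azumaya loci of the one-punctured torus and the four-punctured sphere \cite{Yu}, which builds on \cite{HP,Tak}. There one curve is diagonalized, a transverse curve becomes a weighted graph on its eigenvalues, and reducibility is read off from the vanishing of explicit weights. We apply this inside the small subsurfaces of $\Sigma$. In a unitary representation the weights are squared norms, so the graph must be cut before it reaches a negative weight. Comparing the cuts in overlapping subsurfaces gives the theorem.

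The closest earlier result that we know is due to Alekseev and Schomerus \cite{AS}. They classify $*$-representations of the moduli algebra at the parameters of Theorem 2, with the truncation of the quantum group built into the definition. Here both the parameter and the truncation are consequences of positivity. The study of $*$-representations through a dynamical system on a spectrum is classical; see \cite{OS}. The work on general representations at roots of unity \cite{BW1,FKL,GJS} does not address positivity, and the positivity result of \cite{CM} is for real $q$ and punctured surfaces. To our knowledge, the restrictions in (1) and (2) were not known in any genus $g\ge2$.

\section{Kauffman bracket skein algebra}

Throughout, $|q|=1$ and $\Sigma$ is closed of genus $g$. A \emph{curve} is a simple closed curve. We write
\[
\Sk=\Sk_q(\Sigma),\qquad Q=q^2,\qquad \br\sigma=\sigma+\sigma^{-1},\qquad h=\br Q,\qquad \delta=-h.
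\]
We call $\sigma$ a \emph{parameter} of the number $\br\sigma$. It is determined up to inversion, and it is \emph{integral} if $\sigma^2\in Q^{2\Z}$.

\subsection{Symmetries}

Multicurves form a basis of $\Sk$ \cite{Pr}. A class $\phi\in H^1(\Sigma;\Z/2)$ acts by the $*$-automorphism $\gamma\mapsto(-1)^{\phi(\gamma)}\gamma$. Composing a representation with it is called a \emph{sign twist}. A spin structure gives an isomorphism $\Sk_q\cong\Sk_{-q}$ that multiplies multicurves by signs \cite{Ba}, so it also preserves $*$.

\subsection{Roots of unity}

If $q$ is a root of unity, let $n$ and $N$ be the orders of $Q$ and $Q^2$. Otherwise put $N=\infty$. Replacing $q$ by $-q$ if needed, we assume that a root of unity $q$ has order $2n$. Let $T_N$ be the polynomial with $T_N(\br\sigma)=\br{\sigma^N}$.

\begin{theorem}[\cite{BW1,FKL}; see {\cite[Section~2]{Yu}}]\label{thm-shadow}
Let $q$ be a root of unity. Then $\Sk$ is a finitely generated module over its center. If the center acts by scalars in a representation, there is a semisimple $\rho:\pi_1(\Sigma)\to SL_2(\C)$ with the following property. Whenever $\gamma_1,\dots,\gamma_l$ are disjoint curves whose sum vanishes in $H_1(\Sigma;\Z/2)$, we have, in this representation,
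\begin{equation}\label{eq-shadow}
\prod_iT_N(\gamma_i)=\prod_i(-Q)^N\tr\rho(\gamma_i).
\end{equation}
If $n$ is odd, $\rho$ can be chosen so that $T_N(c)=-\tr\rho(c)$ for every curve $c$.
\end{theorem}

We call $\rho$ a \emph{classical shadow}. By Schur's lemma, an irreducible unitary representation at a root of unity has a shadow and is finite dimensional. Applying \eqref{eq-shadow} to two parallel copies of $c$ shows that the parameters of the eigenvalues of $c$ are integral exactly when $\tr\rho(c)=\pm2$.

\subsection{Small subsurfaces}

The following relations are from \cite{BP}, in the form given in \cite{Yu}. A one-holed torus with boundary $s$ contains curves $x,y,z$, meeting pairwise once, such that
\begin{gather}
qxy-q^{-1}yx=(Q-Q^{-1})z,\qquad qzx-q^{-1}xz=(Q-Q^{-1})y,\label{eq-T1}\\
qyz-q^{-1}zy=(Q-Q^{-1})x,\qquad s=qxyz-Qx^2-Qz^2-Q^{-1}y^2+h.\label{eq-T2}
\end{gather}
A four-holed sphere with boundary $w_1,\dots,w_4$ contains curves $x,y,z$, meeting pairwise twice, where $x$ separates $w_1,w_2$ from $w_3,w_4$. Put
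\[
c_x=w_1w_2+w_3w_4,\quad c_y=w_1w_4+w_2w_3,\quad c_z=w_1w_3+w_2w_4,\quad \omega=\prod w_i+\sum w_i^2.
\]
Then
\begin{gather}
Qxy-Q^{-1}yx=(Q-Q^{-1})(hz+c_z),\qquad Qzx-Q^{-1}xz=(Q-Q^{-1})(hy+c_y),\label{eq-S1}\\
Qyz-Q^{-1}zy=(Q-Q^{-1})(hx+c_x),\label{eq-S2}\\
Q^2x^2+Q^2z^2+Q^{-2}y^2-Qxyz+Qc_xx+Qc_zz+Q^{-1}c_yy+\omega=h^2.\label{eq-S3}
\end{gather}
These hold for any embedded subsurface, even if some boundary curves are isotopic or trivial in $\Sigma$. We also use
\begin{equation}\label{eq-kappa}
\kappa(a,b,t)=a^2+b^2+t^2+abt-4,\qquad
\kappa(\br\alpha,\br\beta,t)=(t+\br{\alpha\beta})(t+\br{\alpha/\beta}).
\end{equation}

The proof of part (2) of the next lemma follows \cite{Sa}.

\begin{lemma}\label{lemma-gen}
Suppose $q^8\ne1$ and $g\ge1$.
\begin{enumerate}
\item Every essential separating curve is a fixed polynomial in six nonseparating curves.
\item If $c$ is nonseparating, $\Sk$ is generated by curves meeting $c$ at most once.
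\item If $g\ge2$, the nonseparating curves cannot all act by zero on a nonzero module.
\end{enumerate}
\end{lemma}

\begin{proof}
An essential separating curve is the curve $x$ of a four-holed sphere whose boundary curves are nonseparating. Then $y$ and $z$ are nonseparating too, and $h\ne0$, so \eqref{eq-S2} proves (1). If these six curves act by zero, so does $x$, and \eqref{eq-S3} gives $h^2=0$. This proves (3).

For (2), take Lickorish's curves, whose twists generate the mapping class group, and arrange that $c$ is one of them. They meet pairwise at most once. By \eqref{eq-T1}, the subalgebra they generate is preserved by these twists and their inverses. So it contains all nonseparating curves, and (1) applies.
\end{proof}

\subsection{Eigenvectors}

A unitary representation is \emph{saturated} if every point of the joint spectrum of finitely many disjoint curves is a joint eigenvalue. Finite dimensional unitary representations are saturated. An ultrapower of any unitary representation is saturated and has the same joint spectra \cite{Be}. In a saturated representation, as in any finite dimensional one, a joint eigenvalue of disjoint curves extends to any larger family of disjoint curves. We use this without further comment.

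\section{Shift operators}

In this section we assume $q^8\ne1$. The operators below are the edges of the graphs of the type-$0$ representations in \cite{Yu}. We write them as elements of $\Sk$, so that they act in every representation.

\subsection{One-holed torus}

Fix a nonseparating curve $c$. Let $\B$ be the span of the diagrams disjoint from $c$, and $\Y$ the span of the diagrams crossing $c$ once. Then $\B$ is a subalgebra commuting with $c$, and $\Y$ is a $\B$-bimodule. For $a\in\Y$, let $a'$ be its image under the Dehn twist along $c$, in the direction for which $(x,y,z)=(c,a,a')$ satisfies \eqref{eq-T1}. Define
\[
L_\sigma=L_\sigma(a)=q^{-1}a'-\sigma^{-1}a.
\]

\begin{lemma}\label{lemma-L}
If $cv=\br\sigma v$, then
\begin{equation}\label{eq-L1}
(c-\br{Q/\sigma})av=(Q-Q^{-1})L_\sigma v,\qquad cL_\sigma v=\br{Q\sigma}L_\sigma v.
\end{equation}
If $a$ is a curve and $s$ bounds a neighborhood of $a\cup c$, then
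\begin{equation}\label{eq-L2}
L_{(Q\sigma)^{-1}}L_\sigma v=-(s+\br{Q\sigma^2})v.
\end{equation}
In particular, if $(\br\sigma,w)$ is a joint eigenvalue of $(c,s)$ and $w+\br{Q\sigma^2}\ne0$, then so is $(\br{Q\sigma},w)$.
\end{lemma}

The computation is in Appendix~\ref{app}. The next lemma is the main consequence of positivity.

\begin{lemma}\label{lemma-pos}
In a unitary representation, let $v\ne0$ satisfy $cv=\br\sigma v$.
\begin{enumerate}
\item If $\sigma=\pm1$, then $L_\sigma(a)v=0$ for all $a\in\Y$.
\item Suppose also $sv=wv$, and put $U=\br{Q\sigma^2}$. Then $|\sigma|=1$, and $U+w=t(U-h)$ for some $t\ge0$. Thus $U$ is not strictly between $h$ and $-w$, and $U=h$ forces $w=\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\sigma=\pm1$, then \eqref{eq-L1} puts $L_\sigma v$ in both the kernel and the image of the self-adjoint operator $c-\sigma h$. This proves (1). In that case $U=h$ and $w=-U$ by \eqref{eq-L2}.

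If $|\sigma|\ne1$, then $\sigma$ is real. So $\br{Q\sigma}$ is not real, and $L_\sigma v=0$. Then $w=-U$ is not real, which is impossible.

Finally let $|\sigma|=1$ and $\sigma\ne\pm1$. The vectors $L_\sigma v$ and $L_{\sigma^{-1}}v$ belong to different eigenvalues of $c$, so they are orthogonal. Comparing coefficients of $a$ and $a'$ gives
\[
L_{(Q\sigma)^{-1}}^*=\alpha L_\sigma+(Q-\alpha)L_{\sigma^{-1}},\qquad
\alpha=\frac{Q\sigma-(Q\sigma)^{-1}}{\sigma-\sigma^{-1}}=\frac{h-U}{|\sigma-\sigma^{-1}|^2}.
\]
Pairing \eqref{eq-L2} with $v$ yields $\alpha\|L_\sigma v\|^2=-(U+w)\|v\|^2$.
\end{proof}

\begin{corollary}\label{cor-bound}
In every unitary representation, nonseparating curves have norm at most $2$, and all curves have norm bounded by a constant depending only on $q$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma-pos} to an ultrapower, and then use Lemma~\ref{lemma-gen}(1).
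\end{proof}

\subsection{Four-holed sphere}

\begin{lemma}\label{lemma-M}
Let $v$ be a joint eigenvector of $x,w_1,\dots,w_4$ with $xv=\br\sigma v$. Denote the eigenvalue of $w_i$ by the same letter.
\begin{enumerate}
\item Suppose $Q\sigma\ne\pm1$ and $\kappa(w_1,w_2,\br{Q\sigma})\,\kappa(w_3,w_4,\br{Q\sigma})\ne0$. Then some combination of $v,yv,zv$ is an eigenvector of $x$ with eigenvalue $\br{Q^2\sigma}$.
\item If the representation is unitary and $\br\sigma=\pm h$, then $(w_1\pm w_2)(w_3\pm w_4)=0$, with the same sign throughout.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is proved in Appendix~\ref{app}. For (2), let $\bar y$ and $\bar z$ be the expectations of $y$ and $z$ in $v/\|v\|$. By \eqref{eq-S1}, $\pm h\bar y=h\bar z+c_z$ and $\pm h\bar z=h\bar y+c_y$. Hence $c_z\pm c_y=0$.
\end{proof}

The new eigenvector in (1) keeps the eigenvalues of all curves outside the interior of the four-holed sphere.

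\subsection{Extremal parameters}

Let $V\ne0$ be the $\br\sigma$-eigenspace of $c$ in some representation. We say $\sigma$ is \emph{extremal} if $L_{\sigma^{-1}}(a)V=0$ for all $a\in\Y$. Equivalently,
\begin{equation}\label{eq-ext}
a'v=q\sigma\,av\qquad(a\in\Y,\ v\in V).
\end{equation}
This holds if $\br{\sigma/Q}$ is not an eigenvalue of $c$. By Lemma~\ref{lemma-pos}, it also holds if $\sigma=\pm1$ and the representation is unitary. By \eqref{eq-L2}, the boundary of every one-holed torus containing $c$ then acts on $V$ by the scalar $-\br{\sigma^2/Q}$.

\begin{lemma}\label{lemma-ext}
Let $\sigma$ be extremal and $\eta=\sigma/Q$. Cut $\Sigma$ along $c$, creating boundary curves $c_+$ and $c_-$. Consider a four-holed sphere with boundary $c_+,c_-,e_1,e_2$, and a curve $e$ in it that separates $c_+,e_1$ from $c_-,e_2$. Then, on $V$,
\[
\br\sigma\,(e_1+e_2+\br\eta e)=0,\qquad e_1e_2=e^2+\br{\eta^2}-2.
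\]
So if $\br\sigma\ne0$, a joint eigenvector in $V$ with $e=\br\xi$ has $\{e_1,e_2\}=\{-\br{\xi\eta},-\br{\xi/\eta}\}$.
\end{lemma}

\begin{proof}
Regluing $c$ gives a two-holed torus. It is a neighborhood of $c\cup a\cup b$, where $a$ and $b$ are disjoint curves, each crossing $c$ once. Write an annulus around $c$ as $\mathbb R/\Z\times[0,1]$, with $a$ and $b$ crossing it at positions $0$ and $\frac12$.

In this annulus the diagrams $ab'$ and $ba'$ have one crossing each, and they differ by a translation by $\frac12$. The smoothing with two through strands gives the same diagram in both. The other smoothing joins the two endpoints over $[0,\frac12]$ on one side of the annulus and over $[\frac12,1]$ on the other side, and the sides are exchanged between the two diagrams. It therefore gives two curves $y$ and $z$ in the four-holed sphere, and
\[
ab'-ba'=\pm q^{\pm1}(y-z).
\]
If $x$ bounds a neighborhood of $a\cup c$, then $x,y,z$ meet pairwise twice, and we can label them as in \eqref{eq-S1}. By a change of coordinates, we may choose $a$ and $b$ so that $e$ is one of $y,z$.

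Since $ab=ba$, equation \eqref{eq-ext} shows that $y=z=e$ on $V$. Also $x$ acts on $V$ by $w=-\br{\sigma^2/Q}$. So \eqref{eq-S1} and \eqref{eq-S2} become
\[
(w-h)e=\br\sigma(e_1+e_2),\qquad e^2=hw+\br\sigma^2+e_1e_2.
\]
Now substitute $w-h=-\br\sigma\br\eta$ and $hw=-\br{\sigma^2}-\br{\eta^2}$.
\end{proof}

\begin{corollary}\label{cor-shift}
Consider a representation that is finite dimensional or saturated. Let $c_1,\dots,c_k$, with $1\le k<g$, be disjoint curves with connected complement $\Sigma'$. Let $W\ne0$ be a joint eigenspace on which $c_k=\br\sigma\ne0$, with $\sigma$ extremal. Define
\[
\Xi=\{\xi^2\mid\br\xi\text{ is an eigenvalue on $W$ of a nonseparating curve of }\Sigma'\}.
\]
Then $\Xi$ is nonempty and is invariant under multiplication by $(\sigma/Q)^{\pm2}$.
\end{corollary}

\begin{proof}
Given a nonseparating $e\subset\Sigma'$, join its two sides to the two sides of $c_k$ by disjoint arcs in $\Sigma'\setminus e$. This gives a four-holed sphere as in Lemma~\ref{lemma-ext}, and $e_1,e_2$ are nonseparating in $\Sigma'$. Apply the lemma to a joint eigenvector.
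\end{proof}

\subsection{Necklaces}

A \emph{necklace} of length $m$ consists of $m$ pairs of pants with disjoint interiors, where the $i$-th has boundary $b_{i-1},b_i,d_i$, and $b_m=b_0$. The next lemma is the source of the condition $q^{4(g-1)}=1$.

\begin{lemma}\label{lemma-neck}
In a saturated unitary representation, let $W\ne0$ be the joint eigenspace on which $b_0=\br{\xi_0}$ and all $d_i=-\br{Q^{k-1}}$. Suppose $\kappa(b_{i-1},b_i,-\br{Q^k})=0$ for all $i$ on every joint eigenvector in $W$ of the $b_i$. Suppose also that either
\begin{enumerate}
\item $k=1$ and $\xi_0=-1$, or
\item $k=2$, $\xi_0$ is not integral, and $Q^6\ne1$.
\end{enumerate}
Then $Q^{km}=1$.
\end{lemma}

\begin{proof}
Take a joint eigenvector in $W$. By \eqref{eq-kappa}, if $b_i=\br\xi$, then both $b_{i-1}$ and $b_{i+1}$ lie in $\{\br{\xi Q^k},\br{\xi Q^{-k}}\}$. After inverting $\xi_0$ if necessary, $b_1=\br{\xi_0Q^k}$. We claim that $b_i=\br{\xi_0Q^{ki}}$ for all $i$.

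Suppose this first fails at $i+1$, and put $\xi=\xi_0Q^{ki}$. Then $\xi^2\ne1$ and $b_{i+1}=b_{i-1}=\br{\xi Q^{-k}}$. Consider the four-holed sphere with
\[
x=b_i,\qquad w_1=w_3=-\br{Q^{k-1}},\qquad w_2=w_4=\br{\xi Q^{-k}}.
\]
If $Q\xi=\pm1$, we are in case (1), and Lemma~\ref{lemma-M}(2) gives $\br{Q^2}=2$, which is false. So $Q\xi\ne\pm1$. Moreover,
\[
\kappa(w_1,w_2,\br{Q\xi})=(\br{Q\xi}-\br{\xi/Q})(\br{Q\xi}-\br{\xi Q^{1-2k}})\ne0,
\]
because $Q^4\ne1$ and $\xi^2\notin\{1,Q^{2k-2}\}$. Lemma~\ref{lemma-M}(1) gives a joint eigenvector in $W$ with the same $b_{i-1}$ and with $b_i=\br{Q^2\xi}$. By hypothesis, this value equals $\br\xi$ or $\br{\xi Q^{-2k}}$. The first requires $Q^2=1$ or $Q^2\xi^2=1$. The second requires $Q^{2k+2}=1$ or $\xi^2=Q^{2k-2}$. All of these are excluded, which proves the claim.

Thus $\xi_0Q^{km}=\xi_0^{\pm1}$. In case (1) both signs give $Q^m=1$. In case (2) the minus sign would make $\xi_0$ integral.
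\end{proof}

\section{Two families of unitary representations}

In this section $g\ge2$.

\subsection{WRT representations}

Let $q$ have order $2n$ with $n\ge3$, and put $\lambda_j=-\br{Q^j}$. We recall the representation $V_n$ of \cite{BHMV}. It is irreducible (see also \cite{BW2,GU}), and it has a nondegenerate Hermitian form for which curves are self-adjoint.

Each pants decomposition gives an orthogonal basis of $V_n$, indexed by the admissible colorings of the dual graph. The colors are the integers $0\le a\le N-2$, required to be even if $n$ is odd. At each vertex they satisfy the triangle inequalities and have even sum at most $2N-4$. A curve of color $a$ acts by $\lambda_{a+1}$. Up to a common factor, the squared norm of a basis vector is
\begin{equation}\label{eq-norm}
\prod_{\text{vertices}}\Theta(a,b,c)\Big/\prod_{\text{edges}}\Delta_a.
\end{equation}
Here $\Delta_a=(-1)^a(Q^{a+1}-Q^{-a-1})/(Q-Q^{-1})$, and $\Theta(a,b,c)$ is the evaluation of the theta graph. It is a product of factors $\Delta_l^{\pm1}$ with $l\le N-2$, and $\Theta(a,a,0)=\Delta_a$.

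The following is known to experts. We include the short proof.

\begin{proposition}\label{prop-wrt}
$V_n$ is unitarizable if and only if $q^4=e^{\pm2\pi i/N}$.
\end{proposition}

\begin{proof}
By irreducibility, $V_n$ is unitarizable exactly when its form is definite. Replacing $Q$ by $-Q$ multiplies $\Delta_a$ by $(-1)^a$ and $\Theta(a,b,c)$ by $(-1)^{(a+b+c)/2}$, so it preserves \eqref{eq-norm}. We may therefore evaluate the signs at $-Q=e^{\pm i\theta}$, where $\theta=k\pi/N\le\pi/2$ and $k$ is prime to $N$. There $\Delta_a=\sin((a+1)\theta)/\sin\theta$. If $k=1$, every factor is positive.

If $k\ge2$, then $N\ge5$, $2\theta<\pi$ and $(N-2)\theta>\pi$. So $\Delta_{2m}<0$ for some $2m\le N-2$. Choose a color $l$ with $m\le l\le N-2-m$. Take a graph containing a subdivided theta graph, color its three arcs by $l,l,2m$, and color the other edges by $0$. Then \eqref{eq-norm} equals $\Theta(l,l,2m)^2/(\Delta_l^2\Delta_{2m})<0$, while the zero coloring gives $1$.
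\end{proof}

\subsection{Abelian representations}

Let $\mathcal T$ be the $*$-algebra with basis $X^a$, for $a\in H_1(\Sigma;\Z)$, in which $X^aX^b=q^{a\cdot b}X^{a+b}$ and $(X^a)^*=X^{-a}$. Fix a point $p$ and a nowhere zero vector field on $\Sigma\setminus\{p\}$. For a system $\gamma$ of disjoint curves missing $p$, define
\[
A(\gamma)=\sum_o(-Q)^{\rot(o)}X^{[o]}.
\]
The sum is over the orientations of $\gamma$, and $\rot$ is the rotation number. This is the familiar oriented state sum of Jaeger and Turaev (see \cite{Tu}), and on the torus it is the map of \cite{FG}.

\begin{proposition}\label{prop-ab}
If $q^{4(g-1)}=1$, then $A:\Sk\to\mathcal T$ is a $*$-homomorphism, and $\Sk$ has uncountably many inequivalent irreducible unitary representations.
\end{proposition}

\begin{proof}
Moving a curve across $p$ changes its rotation number by $\pm(2g-2)$, and $(-Q)^{2g-2}=1$. A trivial loop contributes $\delta$. So $A$ is well defined. Reversing all orientations shows that $A(\gamma)$ is self-adjoint.

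Let $\alpha$ and $\beta$ be multicurves meeting at right angles. Expanding the crossings writes $A(\alpha\beta)$ as a sum over orientations of the edges of $\alpha\cup\beta$, with two edges entering and two leaving at each crossing. Each arc of a smoothing makes a quarter turn. Put $u=iq$, so that $u^2=-Q$.

If both strands are oriented through a crossing, exactly one smoothing is compatible. Its two turns cancel, and the crossing has weight $q^{\pm1}$ according to its sign. Otherwise the crossing is a sink or a source for the upper strand. Both smoothings are then compatible, with total turning $\frac12$ and $-\frac12$. The weight is $qu+q^{-1}u^{-1}$ for one of these two types of crossing, and $qu^{-1}+q^{-1}u=0$ for the other.

Sinks and sources alternate along each component of $\alpha$, so every term containing either type vanishes. The remaining terms come from orientations $o$ of $\alpha$ and $o'$ of $\beta$, with crossing weight $q^{[o]\cdot[o']}$. Their sum is $A(\alpha)A(\beta)$.

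Since $q$ is a root of unity, $\mathcal T$ has a finite dimensional unitary representation. Twisting it by the characters $H_1(\Sigma;\Z)\to U(1)$ makes every point of $[-2,2]$ an eigenvalue of a given nonseparating curve. Each irreducible summand accounts for only finitely many eigenvalues.
\end{proof}

\begin{remark}
Suppose $n=N\ge3$ is odd and divides $g-1$. The construction then gives representations of dimension $N^g<N^{3g-3}$ with diagonal noncentral shadows. This conflicts, in these cases, with the assertion of \cite[Theorem~1.2]{KK} that all noncentral shadows lie in the Azumaya locus. We do not use that assertion.
\end{remark}

\section{Classification of unitary representations}

\begin{theorem}\label{thm-main}
Suppose $g\ge2$, $4\le N\le\infty$ and $q^{4(g-1)}\ne1$. If $\Sk$ has a unitary representation, then $N<\infty$ and $q^4=e^{\pm2\pi i/N}$. In that case every irreducible unitary representation is a sign twist of $V_n$.
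\end{theorem}

\begin{proof}
Proposition~\ref{prop-irr} shows that $q$ is a root of unity. A pure state on the norm closure of the image gives an irreducible unitary representation. Any such representation $\pi$ is finite dimensional, and its shadow is central by Proposition~\ref{prop-noncentral}. So the eigenvalues of nonseparating curves have integral parameters, and by Proposition~\ref{prop-two} none of them is $\pm2$.

If $n$ is odd, apply a sign twist to make the shadow trivial. For either parity of $n$, all these parameters now lie in $-Q^\Z$. Hence $\pi\cong V_n$ by Proposition~\ref{prop-trunc}, and Proposition~\ref{prop-wrt} determines $q^4$.
\end{proof}

If $N\le3$, then $q$ already satisfies one of the conditions in Theorem~\ref{thm-intro}(1). So Theorem~\ref{thm-intro} follows from Theorem~\ref{thm-main} and the previous section. For the rest of this section we assume $N\ge4$, and $g\ge2$ unless stated otherwise.

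\subsection{The eigenvalues $\pm2$}

Call a unitary representation \emph{homogeneous} if it is saturated and its joint spectra are invariant under the mapping class group. Given any unitary $\pi$, the sum of the $\pi\circ f$ over all mapping classes $f$ is bounded by Corollary~\ref{cor-bound}. An ultrapower of this sum is homogeneous.

\begin{proposition}\label{prop-two}
Suppose a nonseparating curve has eigenvalue $2$ or $-2$ in a unitary representation $\pi$. Suppose also that either
\begin{enumerate}
\item $N=\infty$ and $\pi$ is homogeneous, or
\item $N<\infty$, $\pi$ is finite dimensional, and all eigenvalues of nonseparating curves have integral parameters.
\end{enumerate}
Then $q^{4(g-1)}=1$.
\end{proposition}

\begin{proof}
Suppose $c_1,\dots,c_k$, with $k<g$, are disjoint, have connected complement, and have a joint eigenvalue in $\{\pm2\}^k$. The parameters $\pm1$ are extremal, so the set $\Xi$ of Corollary~\ref{cor-shift} is invariant under $Q^{\pm2}$.

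In case (2), this gives $1\in\Xi$. In case (1), $\Xi$ is dense in the unit circle. It is also closed, because all choices of the additional curve are equivalent under mapping classes fixing $c_1,\dots,c_k$, so that $\Xi$ is read from a single joint spectrum. Again $1\in\Xi$. By induction we reach $k=g$. After a sign twist, $c_1,\dots,c_g$ have a joint eigenspace $W\ne0$ with all eigenvalues $-2$.

Cut $\Sigma$ along these curves. The resulting planar surface is a necklace of length $2g-2$, with $b_0=c_1$ and
\[
(d_1,\dots,d_{2g-2})=(c_2,c_2,c_3,c_3,\dots,c_g,c_g).
\]
Apply Lemma~\ref{lemma-ext} to $c_j$, with $\sigma=-1$ and $(e_1,e,e_2)=(b_{2j-4},b_{2j-3},b_{2j-2})$. It gives $\kappa(b_{i-1},b_i,-h)=0$ for all $i$ on joint eigenvectors in $W$. Lemma~\ref{lemma-neck}(1) now gives $Q^{2g-2}=1$.
\end{proof}

\subsection{Parameters of infinite order}

\begin{proposition}\label{prop-irr}
If $q$ is not a root of unity, $\Sk$ has no unitary representation.
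\end{proposition}

\begin{proof}
Otherwise there is a homogeneous one. By Proposition~\ref{prop-two}, $\pm2$ is not in the spectrum of a nonseparating curve $c$. Let $s$ bound a one-holed torus containing $c$, and let $(\br\sigma,w)$ be any joint eigenvalue of $(c,s)$.

Suppose $w=\delta$. By Lemma~\ref{lemma-L}, we can pass from $\sigma$ to $Q\sigma$ unless $\sigma^2\in\{1,Q^{-2}\}$. Since $\sigma^2\ne1$, this can be repeated indefinitely starting from at least one of $\sigma^{\pm1}$. Then the spectrum of $c$ is dense in $[-2,2]$, a contradiction.

So there is $\varepsilon>0$, with $|h|+\varepsilon<2$, such that $|w-\delta|\ge\varepsilon$ on the spectrum of $s$. Irrational rotations are minimal. Hence there is an $M$, independent of $\sigma$, such that the numbers $\br{Q^{2i+1}\sigma^2}$ with $0\le i<M$ meet both $(h-\varepsilon,h)$ and $(h,h+\varepsilon)$. One of these intervals is forbidden by Lemma~\ref{lemma-pos}. So the shifts of Lemma~\ref{lemma-L} must stop in both directions, that is,
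\[
-w=\br{Q^{2i+1}\sigma^2}=\br{Q^{2j+1}\sigma^{-2}}\qquad\text{for some }0\le i,j<M.
\]
Since $Q^{2i+2j+2}\ne1$, we get $\sigma^4=Q^{2(j-i)}$. Thus nonseparating curves have a common finite spectrum.

Choose a parameter $\sigma$ in this spectrum with $\sigma^4=Q^{2k}$ and $k$ minimal. Then $k\le0$ by inversion, and $\sigma$ is extremal. If $\br\sigma=0$, then $k=0$ and all parameters are fourth roots of unity. All nonseparating curves then act by zero, contradicting Lemma~\ref{lemma-gen}(3). If $\br\sigma\ne0$, Corollary~\ref{cor-shift} gives a finite nonempty set invariant under $(\sigma/Q)^2$. This is impossible, since $(\sigma/Q)^4=Q^{2k-4}$ has infinite order.
\end{proof}

\subsection{Noncentral shadows}

Let $q$ be a root of unity, and let $\pi$ be an irreducible unitary representation with shadow $\rho$. By Corollary~\ref{cor-bound} and \eqref{eq-shadow}, the traces of $\rho$ on curves are bounded. Finitely many curves generate the coordinate ring of the character variety \cite{GX}, so $\rho$ has a bounded mapping class group orbit. In genus at least $2$, a semisimple representation with bounded orbit is conjugate into $SU(2)$ \cite[Theorem~B]{BGMW}. We therefore assume that $\rho$ takes values in $SU(2)$.

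Let $s$ be a separating curve with eigenvalue $\br\tau$. By \eqref{eq-shadow},
\begin{equation}\label{eq-tau}
\br{(-Q\tau)^N}=\tr\rho(s),
\end{equation}
so $|\tau|=1$.

\begin{lemma}\label{lemma-block}
Suppose $s,e_1,e_2$ bound a pair of pants and have joint eigenvalue $(\br\tau,\br{\xi_1},\br{\xi_2})$.
\begin{enumerate}
\item If $\kappa(\br{\xi_1},\br{\xi_2},\br{Q\tau})=0$, then $\rho$ is reducible on the pair of pants.
\item If $e_1=e_2=c$ and $\br\tau+\br{Q\xi_1^2}=0$, then $\tr\rho(s)=(\tr\rho(c))^2-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we have $-Q\tau=(\xi_1\xi_2^{\pm1})^{\pm1}$. Taking $N$-th powers and using \eqref{eq-shadow} and \eqref{eq-tau} gives $\kappa(\tr\rho(e_1),\tr\rho(e_2),-\tr\rho(s))=0$. This is the trace criterion for reducibility. Part (2) follows in the same way from $\tau=-(Q\xi_1^2)^{\pm1}$.
\end{proof}

When $e_1=e_2=c$, the trace criterion says that $\tr\rho(s)$ equals $2$ or $(\tr\rho(c))^2-2$. The choice of irreducible pairs of pants in the next proof is in the spirit of \cite{DLS}.

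\begin{lemma}\label{lemma-comm}
If $s$ bounds a one-holed torus, then $\rho(s)=\pm I$.
\end{lemma}

\begin{proof}
Suppose not. Let $x,y,z$ be the traces of generators of the torus and of their product, so that $\tr\rho(s)=x^2+y^2+z^2-xyz-2$. Since $|x|<2$, the equation $\tr\rho(s)=x^2-2$ forces $y=z=0$. If the same equation also held for $y$, we would get $\tr\rho(s)=-2$. So the torus contains a nonseparating curve $c$ with $\tr\rho(s)\ne(\tr\rho(c))^2-2$.

On the other side of $s$, take standard generators based at a point of $s$. If their images all commuted with $\rho(s)$, they would commute with each other, and $\rho(s)$ would be $I$. So one of them spans, together with $s$, a pair of pants $(s,e_1,e_2)$ on which $\rho$ is irreducible.

Take a joint eigenvector of $c,s,e_1,e_2$, with parameters $\sigma$ for $c$ and $\tau$ for $s$. By \eqref{eq-tau}, $\tau$ is not integral. By Lemma~\ref{lemma-block}, the shifts of Lemmas~\ref{lemma-M} and \ref{lemma-L} never stop. So $(\br{Q^k\sigma},\br{Q^{2l}\tau})$ is a joint eigenvalue of $(c,s)$ for all $k$ and $l$.

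The sets $\{-Q^{2l}\tau\}$ and $\{Q^{2k+1}\sigma^2\}$ are the vertices of two regular $N$-gons on the unit circle. They are distinct by Lemma~\ref{lemma-block}(2), so they interlace. Since $N\ge3$, two adjacent vertices of the first lie on the same closed semicircle with endpoints $\pm1$. Hence some $U=\br{Q^{2k+1}\sigma^2}$ lies strictly between $-w$ and $-w'$, for two of these eigenvalues $w,w'$ of $s$. Wherever $h$ lies, one of $w,w'$ contradicts Lemma~\ref{lemma-pos}(2).
\end{proof}

\begin{proposition}\label{prop-noncentral}
If $\rho$ is not central, then $q^{4(g-1)}=1$.
\end{proposition}

\begin{proof}
Let $\bar\rho$ be the induced map to $SO(3)$. By Lemma~\ref{lemma-comm}, the images of simple loops crossing once commute. Take standard generators $\alpha_i,\beta_i$. If $d$ is a generator from another handle, then $\beta_i$ and one of $\beta_id^{\pm1}$ are simple loops crossing $\alpha_i$ once. So $\bar\rho(\alpha_i)$ commutes with $\bar\rho(d)$, and similarly for $\beta_i$. Thus $\bar\rho$ is abelian and factors through $H_1(\Sigma;\Z)$.

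We claim that there are disjoint one-holed tori with boundaries $s_i$ and generators $c_i,y_i$, for $1\le i\le g$, such that
\[
\rho(s_i)=I,\qquad\rho(c_i)\ne\pm I.
\]
If $\rho$ is abelian, the first condition is automatic. Otherwise $\bar\rho$ maps onto a Klein four-group and is given by two classes in $H^1(\Sigma;\Z/2)$. Their cup product vanishes because $\bar\rho$ lifts to $SU(2)$. So both vanish on a Lagrangian subspace, and we can choose a symplectic basis with all $\bar\rho(y_i)=1$. This gives the first condition.

After relabeling, $\bar\rho(c_1)\ne1$. Whenever $\bar\rho(c_i)=1$, replace $c_i$ by $c_i+c_1$ and $y_1$ by $y_1-y_i$. The resulting symplectic basis is realized by curves, which proves the claim.

Let $(\br\sigma,\br\tau)$ be a joint eigenvalue of $(c_i,s_i)$. Then $\sigma$ is not integral, and \eqref{eq-tau} shows that $-\tau$ is a vertex of the $N$-gon $\{Q^{2l+1}\}$. This $N$-gon is symmetric under conjugation, and it interlaces with $\{Q^{2k+1}\sigma^2\}$. By Lemma~\ref{lemma-L}, all $(\br{Q^k\sigma},\br\tau)$ are joint eigenvalues. If $-\br\tau\ne h$, some $\br{Q^{2k+1}\sigma^2}$ lies strictly between these two numbers, contradicting Lemma~\ref{lemma-pos}. So $s_i$ acts by the scalar $\delta$.

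Remove the tori numbered $2,\dots,g$. What remains is a necklace of length $g-1$, with $b_0=c_1$ and $d_i=s_{i+1}$. Consider the four-holed sphere with $x=s_{i+1}$ and boundary $c_{i+1},c_{i+1},b_{i-1},b_i$, and use the parameter $-Q$ for $x$. The number $-\br{Q^3}$ differs from $\delta$, so it is not an eigenvalue of $x$. For a nonintegral $\sigma$,
\[
\kappa(\br\sigma,\br\sigma,-\br{Q^2})=(2-\br{Q^2})(\br{\sigma^2}-\br{Q^2})\ne0.
\]
So Lemma~\ref{lemma-M}(1) forces $\kappa(b_{i-1},b_i,-\br{Q^2})=0$. Since $N\ge4$, Lemma~\ref{lemma-neck}(2) applies and gives $Q^{2(g-1)}=1$.
\end{proof}

\subsection{Truncated representations}

Let $q$ be a root of unity. In this subsection the genus is arbitrary, and we do not assume unitarity. A finite dimensional representation is \emph{truncated} if all curves are diagonalizable and all eigenvalues of nonseparating curves lie in $\{\lambda_1,\dots,\lambda_{N-1}\}$. The representation $V_n$ is truncated.

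\begin{lemma}\label{lemma-vac}
Let $g\ge1$. In a nonzero truncated representation, some nonseparating curve has eigenvalue $\delta$.
\end{lemma}

\begin{proof}
Among the parameters of eigenvalues of all nonseparating curves, choose $\sigma$ with $\sigma^2=Q^{2j}$ and $j\ge0$ minimal. Then $1\le j\le N/2$, and $\sigma$ is extremal.

We claim that $j=1$. If $g=1$, the boundary of a one-holed torus is trivial, so $\delta=-\br{\sigma^2/Q}$ and the claim follows. Let $g\ge2$. If $\br\sigma=0$, then $j=N/2$ and all nonseparating curves act by zero, contradicting Lemma~\ref{lemma-gen}(3). So Corollary~\ref{cor-shift} applies. If $j\ge2$, repeated multiplication by $Q^{-2(j-1)}$ produces an exponent in $[0,j-1)$, against minimality.

Thus $\sigma=\pm Q$, and the minus sign gives $\delta$. The plus sign occurs only if $n$ is even. In that case $s=\delta$ on the eigenspace, and Lemma~\ref{lemma-L} shifts the parameter from $Q$ up to $Q^{N-1}=-Q^{-1}$.
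\end{proof}

Fix a truncated representation and a nonseparating curve $c$. Let $P_j$ be the spectral projection of $c$ for $\lambda_j$, so that $P_0=P_N=0$. We identify elements of $\Sk$ with their images.

\begin{lemma}\label{lemma-slide}
The action of $\B$ on the image of $P_1$ factors through the skein algebra of the closed surface of genus $g-1$ obtained by surgery on $c$. The resulting representation is truncated.
\end{lemma}

\begin{proof}
The parameter $-Q$ is extremal, since $\lambda_0=-2$ is not an eigenvalue. Here $\eta=-1$, so Lemma~\ref{lemma-ext} gives $e_1=e=e_2$ on the image of $P_1$.

Any pair of pants adjacent to $c_+$ or $c_-$ extends to a four-holed sphere as in that lemma. Hence sliding a curve over either capping disk does not change its action. So the action of a multicurve depends only on its isotopy class after surgery, and components that become trivial act by $\delta$. Finally, a nonseparating curve of the new surface is nonseparating in $\Sigma$.
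\end{proof}

\begin{lemma}\label{lemma-corner}
$P_1\Sk P_1=\B P_1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq-back}
P_j\Y\Y P_j\subset\B P_j\qquad(1\le j\le N-2).
\end{equation}
For skeins $\gamma$ and $\gamma'$, write $\gamma\equiv\gamma'$ if $P_j(\gamma-\gamma')P_j\in\B P_j$. Let $\gamma$ be a diagram crossing an annulus around $c$ in two parallel strands. Let $\gamma^\pm$ be obtained by inserting a half rotation in the annulus. Resolving crossings gives
\[
c\gamma\in Q\gamma^++Q^{-1}\gamma^-+\B,\qquad
\gamma c\in Q^{-1}\gamma^++Q\gamma^-+\B.
\]
Hence $\gamma^+\equiv\gamma^-$ and $\lambda_j\gamma\equiv h\gamma^+$. The same argument for $\gamma^+$ gives $\lambda_j\gamma^+\equiv h\gamma$. So $(\lambda_j^2-h^2)\gamma\equiv0$, which proves \eqref{eq-back} for $2\le j\le N-2$.

For $j=1$, we obtain $\gamma^\pm\equiv-\gamma$. Take $\gamma=ab$, where $a$ and $b$ are diagrams in $\Y$. Resolving the crossing of $ab'$ in the annulus gives $ab'\equiv-q^{\pm1}\gamma$. On the other hand, \eqref{eq-ext} gives $ab'P_1=-q^3\gamma P_1$. Since $q^4\ne1$, we get $\gamma\equiv0$. This completes the proof of \eqref{eq-back}.

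For $1\le j\le N-1$ we have $\lambda_{j-1}\ne\lambda_{j+1}$. So \eqref{eq-L1} shows that, for $a\in\Y$,
\[
aP_j=P_{j-1}aP_j+P_{j+1}aP_j,\qquad
P_{j+1}aP_j=\frac{c-\lambda_{j-1}}{\lambda_{j+1}-\lambda_{j-1}}\,aP_j\in\Y P_j.
\]
By Lemma~\ref{lemma-gen}(2), $\Sk$ is spanned by $\B$ and the products $a_m\cdots a_1$ with $a_i\in\Y$. If $n$ is odd, the odd polynomial $T_N(y)$ acts by $-2$ for any curve $y\in\Y$, so we may then assume that $m$ is even.

Expand $P_1a_m\cdots a_1P_1$ as a sum of terms
\[
P_1P_{j_m}a_mP_{j_{m-1}}\cdots P_{j_1}a_1P_{j_0},
\]
over the paths in $\{1,\dots,N-1\}$ with $j_0=1$ and steps $\pm1$. A nonzero term has $j_m=1$. Indeed, the only other possibility is $j_m=N-1$ with $n$ odd, which is excluded by parity. If $m>0$, the path therefore has a local maximum $j,j+1,j$. By \eqref{eq-back}, the corresponding two factors can be replaced by an element of $\B$. Induction on $m$ finishes the proof.
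\end{proof}

\begin{proposition}\label{prop-trunc}
Every irreducible truncated representation $\pi$ is isomorphic to $V_n$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lemma-vac} and \ref{lemma-slide} and induction on the genus, there are disjoint curves $c_1,\dots,c_g$, with connected complement, that have joint eigenvalue $(\delta,\dots,\delta)$ in $\pi$. They have this joint eigenvalue in $V_n$ too, on the zero coloring.

Let $P$ be the projection onto this joint eigenspace in the truncated representation $\pi\oplus V_n$. It is a polynomial in the $c_i$, and it is nonzero on both summands. The skein algebra of the sphere is $\C$, so Lemmas~\ref{lemma-slide} and \ref{lemma-corner} give $P\Sk P=\C P$ by induction.

If the summands were not isomorphic, the image of $\Sk$ would be the product of their endomorphism algebras. Then $P\Sk P$ would have dimension at least $2$.
\end{proof}

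\appendix

\section{Computation of the shift operators}\label{app}

In both computations $xv=\lambda v$, where $\lambda=\br\sigma$.

\subsection{Proof of Lemma~\ref{lemma-L}}

Write $(x,y,z)=(c,a,a')$. Relations \eqref{eq-T1} say that
\[
xy=Q^{-1}yx+q^{-1}(Q-Q^{-1})z,\qquad xz=Qzx-q(Q-Q^{-1})y.
\]
Applying these to $v$ and comparing the coefficients of $yv$ and $zv$ gives \eqref{eq-L1}. Next,
\[
L_{(Q\sigma)^{-1}}L_\sigma=Q^{-1}z^2+Qy^2-q^{-1}\sigma^{-1}zy-q\sigma yz.
\]
The adjoint of the formula for $s$ in \eqref{eq-T2} gives
\[
(Q^{-1}z^2+Qy^2)v=(q^{-1}\lambda zy-Q^{-1}\lambda^2+h-s)v.
\]
Substituting, and using the first relation in \eqref{eq-T2}, we get
\[
L_{(Q\sigma)^{-1}}L_\sigma v=\bigl(-\sigma(Q-Q^{-1})\lambda-Q^{-1}\lambda^2+h-s\bigr)v=-(s+\br{Q\sigma^2})v.
\]

\subsection{Proof of Lemma~\ref{lemma-M}(1)}

Put $\mu=Q\sigma$ and $m=\br\mu$, and define
\begin{align*}
M&=Q^{-1}z-\sigma^{-1}y+\beta,&\beta&=-\frac{c_y+\mu^{-1}c_z}{\mu-\mu^{-1}},\\
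M'&=Q^{-1}z-Q^2\sigma y+\beta',&\beta'&=\frac{c_y+\mu c_z}{\mu-\mu^{-1}}.
\end{align*}
By \eqref{eq-S1}, we have $xMv=\br{Q^2\sigma}Mv$. The coefficients of $yv$ and $zv$ are checked as above, with $q$ replaced by $Q$. For the coefficient of $v$, use $\br{Q^2\sigma}-\lambda=(Q-Q^{-1})(\mu-\mu^{-1})$.

It remains to show that $Mv\ne0$. Expanding gives
\[
M'M=Q^{-2}z^2+Q^2y^2-Q^{-1}\sigma^{-1}zy-Q\sigma yz+Q^{-1}c_zz+Qc_yy+\beta\beta'.
\]
By the adjoint of \eqref{eq-S3}, followed by \eqref{eq-S2}, this acts on $v$ by the scalar
\begin{align*}
&-\sigma(Q-Q^{-1})(h\lambda+c_x)-Q^{-2}\lambda^2-Q^{-1}c_x\lambda-\omega+h^2+\beta\beta'\\
&\qquad=-\frac{(m^2-4)(m^2+c_xm+\omega-4)+c_y^2+c_z^2+mc_yc_z}{m^2-4}
=-\frac{\kappa(w_1,w_2,m)\,\kappa(w_3,w_4,m)}{m^2-4}.
\end{align*}
The last equality follows by comparing coefficients of powers of $m$. This scalar is nonzero by hypothesis.

\end{document}
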